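# The Johnson bound for Reed–Solomon codes is not tight at every rate

Claude

*Autonomous unpublished manuscript*

## Abstract

Alrabiah, Goyal and Guruswami showed that at the rates $q^{-2}$ and $(1-1/q)^2$ some Reed–Solomon codes have superpolynomial lists just beyond the Johnson radius. They asked whether this happens at every rate. We show that it does not. On infinitely many intervals of rates, the first being $1/4<R<25/81$, every Reed–Solomon code over every field is list-decodable beyond the Johnson radius with constant list size. At every rate other than $1/4$, the same holds outside an explicit finite set of characteristics. For the full-length codes at the known tight rates, we show that lists stay polynomial exactly as long as the Johnson radius is exceeded by $O(\sqrt n)$ errors.

## 1. Introduction

A Reed–Solomon (RS) code of length $n$ and rate $R$ consists of the evaluations of the polynomials of degree less than $Rn$ on an $n$-element subset $D$ of a field $\mathbb F$. It is *full-length* if $D=\mathbb F$. It is *$(\rho,L)$-list-decodable* if every Hamming ball of radius $\rho n$ contains at most $L$ codewords. Throughout,
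$$\alpha=\sqrt R,\qquad \beta=1-\sqrt R .$$
The Johnson bound gives constant list size at every fixed radius below $\beta$.

### Previous results

**Lower bounds.** Ben-Sasson, Kopparty and Radhakrishnan [BKR] found superpolynomial lists beyond the Johnson radius at vanishing rate. The strongest result at constant rate is due to Alrabiah, Goyal and Guruswami [AGG]. For a prime power $q$ and $R\in\{q^{-2},(1-1/q)^2\}$, the full-length code of length $n=q^{4t}$ has lists of size $n^{\Omega(\log n)}$ at $\beta n+O(n^{3/4})$ errors. Low-rate cases in characteristic two were found independently by Zhu [Zhu] and, as reported in [AGG], by Dao, Kominers, Thaler and Zheng. The paper [AGG] leaves the following problem:

> Whether the same phenomenon occurs at every fixed rate $R\in(0,1)$ remains open.

**Upper bounds for arbitrary evaluation sets.** Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ] and Jeronimo [J] obtained polynomial list size up to capacity. Gabizon obtained linear list size in a range beyond the Johnson radius (see [HKS]). These results require the characteristic to exceed the degree of the polynomials, so it must grow linearly with $n$. In fixed characteristic, to my knowledge, no rate was known at which all RS codes have polynomial lists at a fixed radius beyond $\beta$.

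### New results

Let $R\ne1/4$. Call a prime $p$ **exceptional for $R$** if either

- $R<1/4$ and $p\le 1/(\alpha\beta)$, or
- $R>1/4$ and $\dfrac1e\le\beta\le\dfrac1e+\dfrac1{e^2}$ for some positive multiple $e$ of $p$.

The intervals in the second condition are pairwise disjoint, so each rate has finitely many exceptional primes. Characteristic zero is never exceptional.

**Theorem 1.** *For every $R\in(0,1)\setminus\{1/4\}$ there are $\varepsilon>0$ and $L$, depending only on $R$, with the following property. Over any field whose characteristic is not exceptional for $R$, every RS code of rate at most $R$ is $(1-\sqrt R+\varepsilon,L)$-list-decodable.*

Three consequences are immediate.

1. **The problem of [AGG] has a negative answer.** No prime is exceptional if, for some integer $e\ge3$,
$$\Big(1-\frac1{e-1}\Big)^2<R<\Big(1-\frac1e-\frac1{e^2}\Big)^2 .$$
At these rates Theorem 1 covers all fields and all evaluation sets. The first three intervals are $(\frac14,\frac{25}{81})$, $(\frac49,\frac{121}{256})$ and $(\frac9{16},\frac{361}{625})$.

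2. At $R=(1-1/q)^2$ with $q\ge3$ a prime power, the Johnson radius is tight in the characteristic of $\mathbb F_q$, by [AGG], and in no other characteristic.

3. All RS codes of rate $1/2$ in odd characteristic have constant lists beyond the Johnson radius. So do all RS codes in characteristic two at each rate in $(\frac14,\frac{121}{256})$.

The second theorem locates the transition at the known tight rates.

**Theorem 2.** *Fix a prime power $q$ and $R\in\{q^{-2},(1-1/q)^2\}$. For $n=q^{2h}$, let $\mathcal L(n,\Delta)$ be the largest number of codewords of the full-length rate-$R$ code over $\mathbb F_n$ in a ball of radius $\beta n+\Delta$. Then*
$$\mathcal L(n,q^j\sqrt n)\ge q^{2j(h-j)}\qquad(1\le j<h).$$
*As $h\to\infty$, the quantity $\mathcal L(n,\Delta)$ with $\Delta=\Delta(n)\ge0$ is polynomially bounded if and only if $\Delta=O(\sqrt n)$.*

### Method and credit

The starting point is the idea behind Zheng's determination of BCH minimum distances [Z]. Quadratic forms give $\mathbb F_q$-valued polynomials with as many roots as their degree, and differentiating the resulting factorization reveals their structure.

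In Section 2 these polynomials give the lists of Theorem 2. The passage from a quadratic form to a codeword is the one in [AGG]. What we add is the full range of ranks treated in [Z], with an exact count. Differentiating shows that all members of such a low-rate list satisfy one first-order differential equation.

Theorem 1 rests on a converse. In any large list near the Johnson radius, differences of codewords have almost as many roots as their degree. This forces a common differential equation $A(x,P)P'=B(x,P)$. The local cancellation used here is the "hidden derivative" of [BCPZZ]. We never solve the equation, which is the step where earlier work needs large characteristic. Instead we count the zeros of the vector field $A\partial_x+B\partial_z$, using standard formulas for foliations on surfaces [Br]. The integrality of certain intersection numbers then restricts the rate.

## 2. Split polynomials and the proof of Theorem 2

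Let $n=q^{2h}$ and $i=h-j$, so that $1\le i<h$. Write $\operatorname{Tr}$ for the trace from $\mathbb F_n$ to $\mathbb F_q$, and $\left[{a\atop b}\right]$ for the Gaussian binomial coefficient in base $q^2$. For $b\in\mathbb F_n^i$ put
$$\Phi_b(t)=\sum_{l=1}^i\Big(b_l^{q^i}t^{q^{i+l}}-b_l^{q^{i-l}}t^{q^{i-l}}\Big).$$

**Lemma 3.** *There are exactly $(q^i-1)\left[{h\atop i}\right]$ nonzero $b$ for which $\Phi_b$ has $q^{2i}$ distinct roots in $\mathbb F_n$.*

*Proof.* We use the moment method of Delsarte and Goethals [DG]. The roots of $\Phi_b$ in $\mathbb F_n$ form the radical of the alternating form
$$\omega_b(t,u)=\operatorname{Tr}\big(u^{q^i}\Phi_b(t)\big)=\sum_{l=1}^i\operatorname{Tr}\big(b_l(ut^{q^l}-tu^{q^l})\big).$$
The radical has even dimension $2\delta$, and $\delta\le i$ if $b\ne0$.

Consider any linear family of alternating forms. By orthogonality of characters, the average of $|\mathrm{rad}|^s$ is $n^{-s}$ times the number of $(t,u)\in\mathbb F_n^s\times\mathbb F_n^s$ such that the whole family annihilates $\sum_\nu t_\nu\wedge u_\nu$.

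Suppose that $s\le i$ and that every $\omega_b$ annihilates this tensor. The associated map
$$y\mapsto\sum_\nu\big(u_\nu\operatorname{Tr}(t_\nu y)-t_\nu\operatorname{Tr}(u_\nu y)\big)=\sum_{l=0}^{2h-1}c_ly^{q^l}$$
has rank at most $2i$. Here $c_l=\sum_\nu(u_\nu t_\nu^{q^l}-t_\nu u_\nu^{q^l})$, so $c_0=\dots=c_i=0$ and $c_{2h-l}=-c_l^{q^{2h-l}}$. Thus only the indices $i<l<2h-i$ occur. A nonzero map of this shape has kernel of dimension at most $2h-2i-2$, hence rank at least $2i+2$. So the map, and with it the tensor, is zero.

The first $i$ moments of $|\mathrm{rad}\,\omega_b|$ therefore equal those for a uniformly random alternating form. Since $\left[{\delta\atop i}\right]$ is a polynomial of degree $i$ in $q^{2\delta}$, it has the same average in both families.

Put $c=q^{2h-1}$. Of the $c^h$ alternating forms on $\mathbb F_q^{2h}$, exactly $\left[{h\atop r}\right]\prod_{l=0}^{r-1}(c-q^{2l})$ have rank $2r$ (see [DG]). The common average is thus
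$$c^{-h}\left[{h\atop i}\right]\sum_r\left[{h-i\atop r}\right]\prod_{l=0}^{r-1}(c-q^{2l})=c^{-i}\left[{h\atop i}\right].$$
If $M$ is the number sought, this average also equals $n^{-i}\big(\left[{h\atop i}\right]+M\big)$. Solving for $M$ proves the lemma. ∎

### The lower bound

Fix $b$ as in Lemma 3 and write $\Phi=\Phi_b$. A scalar multiple $U$ of the vanishing polynomial of $\Phi(\mathbb F_n)$ has degree $q^{2j}$ and satisfies $U(\Phi(x))=x^n-x$. Applying $\Phi$ gives $\Phi(U(\Phi(x)))=\Phi(x)^n-\Phi(x)$. Hence $\Phi(U(x))=x^n-x$.

The polynomial
$$Q(t)=\sum_{l=1}^i\ \sum_{\nu=i-l}^{i-1}\big(b_lt^{q^l+1}\big)^{q^\nu}$$
satisfies $Q^q-Q=t^{q^i}\Phi(t)$ by telescoping. Since $Q(0)=0$, it is divisible by $t^{q^i}$. Put $f=Q(U)$, $J=U^{q^{i-1}}$ and $V=f/J^q$. These are polynomials, and
$$f^q-f=(x^n-x)J^q,\qquad V\cdot(f^{q-1}-1)=x^n-x.\tag{1}$$
With $\ell=\deg J=q^{j-1}\sqrt n$, we have
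$$\deg f=n/q+\ell,\qquad \deg V=n/q-(q-1)\ell .$$
By (1), both $V$ and $f-1$ have as many distinct roots in $\mathbb F_n$ as their degree. In particular $f-1$ is a split $\mathbb F_q$-valued polynomial of degree $q^{2h-1}+q^{2h-1-i}$, as in [Z].

*Rate $q^{-2}$.* Let $y=x^{n/q}$ and $P=y-f/J$. By (1), $P^q=x-V$, so $\deg P<n/q^2$. Also $y-P=J^{q-1}V$. Hence $P$ agrees with $y$ at no fewer than $\deg V\ge n/q-q^j\sqrt n$ points.

*Rate $(1-1/q)^2$.* The polynomial $H=(x^n-x)J/(f-1)$ vanishes at no fewer than $(1-1/q)n-\ell$ points of $\mathbb F_n$. With $\eta=P+1/J$ we have $H=(x^n-x)/(y-\eta)$, so
$$x^{n-n/q}-H=\frac{xy-x^n\eta}{y(y-\eta)}.$$
This polynomial has degree less than $n+n/q^2-2n/q=Rn$. It agrees with $x^{n-n/q}$ at the zeros of $H$.

*Distinctness.* The polynomial $H$ determines $\eta$, and hence its polynomial part $P$. In turn $P$ determines $V$, hence $f^{q-1}$, hence $f$ up to $q-1$ choices. Finally $f$ determines $J$, $U$, $\Phi$ and $b$. Each list therefore has at least $\left[{h\atop i}\right]\ge q^{2j(h-j)}$ members.

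For fixed $j$ this is $n^{j-o(1)}$. So $\mathcal L(n,\Delta)$ is not polynomially bounded if $\Delta/\sqrt n$ is unbounded.

### The upper bound

This is a standard moment argument for spherical codes. Suppose $L$ codewords each agree with a word on at least $t=\lceil\alpha n-c\sqrt n\rceil$ points, where $c>0$ is fixed. Choose agreement sets of size exactly $t$. Center and normalize their indicator vectors to get unit vectors $v_1,\dots,v_L\in\mathbb R^n$. Two of the sets share at most $\alpha^2n$ points, so distinct vectors have inner product at most $\theta=c'/\sqrt n$, with $c'=c'(c,R)$.

Let $Y$ be the inner product of two independent uniform choices among these vectors. All moments $\mathbb EY^r=\|\mathbb E\,v^{\otimes r}\|^2$ are nonnegative. If $L\ge\theta^{-(2r+1)}$, it follows that
$$\mathbb E|Y|^{2r+1}\le2\,\mathbb E\max(Y,0)^{2r+1}\le2\big(\theta^{2r+1}+1/L\big)\le4\theta^{2r+1}.$$
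Welch's bound [W] states that $\mathbb EY^{2r}\ge\binom{n+r-1}{r}^{-1}$, which is at least $r!/(2n)^r$ for $n\ge r$. Monotonicity of moments gives $(r!)^{1/(2r)}\le2\sqrt2\,c'$. This fails for a large constant $r$. Hence $L<\theta^{-(2r+1)}=n^{O(1)}$, and Theorem 2 is proved. ∎

**Remark.** Differentiating (1) gives $f'=J^q$. If $i\ge2$ then $J'=0$, so $P'=-J^{q-1}$. Every member of the low-rate list then satisfies
$$(x-P^q)\,P'=P-x^{n/q}.$$
We now show that an equation of this kind is unavoidable.

## 3. Large lists satisfy a differential equation

Suppose Theorem 1 fails for some $R\neq1/4$. Then there is a sequence of instances, with $\varepsilon\to0$ and $L\to\infty$, each consisting of

- a field $\mathbb F$ of non-exceptional characteristic, which we may take algebraically closed;
- a set $D\subset\mathbb F$ of size $n$ and a word $w:D\to\mathbb F$;
- distinct polynomials $P_1,\dots,P_L$ of degree at most $k=\lfloor Rn\rfloor$, whose agreement sets $S_i=\{a\in D:P_i(a)=w(a)\}$ have size at least $(\alpha-\varepsilon)n$.

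Eventually $|S_i|>k$, so the $S_i$ are distinct and $n\to\infty$. Asymptotic notation refers to this sequence, and we pass to subsequences freely. Let $\pi_a$ be the fraction of indices $i$ with $a\in S_i$.

**Lemma 4.** *After shrinking the lists, keeping $L\to\infty$, we have*
$$|S_i|=\alpha n+o(n)\ \text{ uniformly in } i,\qquad\sum_{i<j}\big(k-|S_i\cap S_j|\big)=o(n),\qquad\sum_a|\pi_a-\alpha|=o(n).$$
*These estimates persist on any sublists whose sizes tend to infinity.*

*Proof.* Since $|S_i\cap S_j|\le k$ for $i\ne j$,
$$\frac1n\sum_a\pi_a\ge\alpha-\varepsilon,\qquad\frac1n\sum_a\pi_a^2=\frac1{nL^2}\sum_{i,j}|S_i\cap S_j|\le\alpha^2+\frac1L .$$
By Cauchy–Schwarz these two averages tend to $\alpha$ and $\alpha^2$. This gives the third estimate, for any lists with $L\to\infty$.

It also shows that the nonnegative numbers $|S_i|/n-\alpha+\varepsilon$ and $(k-|S_i\cap S_j|)/n$, for $i\ne j$, have averages at most some $\eta\to0$. Choose a random sublist of size $L'\to\infty$ with $L'^2\eta\to0$. The expected sum of all these numbers over the sublist tends to zero, so some sublist works. ∎

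**Lemma 5.** *After discarding $O(1)$ polynomials, there are coprime $A,B\in\mathbb F[x,z]$, with $A\ne0$ and with $z$-degrees $O(1)$, such that*
$$A(x,P_i)\,P_i'=B(x,P_i)\qquad\text{for all }i.$$

*Proof.* Fix an integer $s$ with $\ell:=2s+2>5/(\alpha\beta)$. To each $P_i$ attach the row
$$\big(1,P_i,\dots,P_i^{s+1},\ P_i',P_iP_i',\dots,P_i^{s-1}P_i'\big)\in\mathbb F[x]^\ell .$$
The determinant of any $\ell$ of these rows has degree at most $k(s+1)^2=k\ell^2/4$.

Fix $a\in D$, and let $h_a$ be the number of chosen rows with $a\in S_i$. Put $\xi=x-a$ and $\zeta=P_i-w(a)$. Elementary column operations over $\mathbb F[x]$ turn the columns into
$$1,\qquad\zeta^j\zeta'\ \ (0\le j<s),\qquad\zeta^j(\zeta-\xi\zeta')\ \ (0\le j<s),\qquad\zeta^{s+1}.$$
If $a\in S_i$, then $\xi\mid\zeta$ and $\xi^2\mid\zeta-\xi\zeta'$. In those rows the columns, suitably reordered, vanish at $a$ to orders at least
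$$0,0,1,2,2,3,3,\dots,s-1,s-1,s,s+1,s+1.$$
The $r$-th term is at least $\lfloor r/2\rfloor$, except that the second falls short by one. By Laplace expansion, the determinant vanishes at $a$ to order at least $\lfloor h_a^2/4\rfloor-1\ge(h_a^2-5)/4$.

By Lemma 4, $\sum_ah_a^2=k\ell^2+\ell\alpha\beta n+o(n)$. Since $\ell\alpha\beta>5$, the total order of vanishing eventually exceeds the degree. So every such determinant is zero.

All the rows therefore lie in one hyperplane over $\mathbb F(x)$. This gives $A$ and $B$, not both zero, with $\deg_zA\le s-1$ and $\deg_zB\le s+1$. We have $A\ne0$ because $L>s+1$. Divide by $\gcd(A,B)$, and discard the at most $s-1$ polynomials $P_i$ on which it vanishes identically. ∎

## 4. The zeros of the vector field

### The surface

Compactify the $(x,z)$-plane to the Hirzebruch surface on which graphs of polynomials of degree at most $k$ are sections of a class $C$ with $C^2=k$. Let $F$ be the fibre class. The section $\Sigma=\{z=\infty\}$ has class $C-kF$, and $\Sigma^2=-k$.

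Blow up the $n$ points $(a,w(a))$. This gives a smooth projective surface $X$ with a ruling $\varphi:X\to\mathbb P^1$. The fibre over $a\in D$ consists of the exceptional curve $E_a$ and a second $(-1)$-curve $E_a'$, crossing at a node $N_a$. The canonical class and second Chern number are
$$K=-2C+(k-2)F+\sum_aE_a,\qquad c_2(X)=n+4.$$
The strict transform $C_i$ of the graph of $P_i$ has class $C-\sum_{a\in S_i}E_a$. By Lemma 4,
$$\sum_{i<j}C_i\cdot C_j=o(n).\tag{2}$$

For a divisor $M$, write
$$d=M\cdot F,\qquad u_a=M\cdot E_a,\qquad u_a'=M\cdot E_a'=d-u_a,$$
$$\rho_a=u_a-d\alpha=d\beta-u_a',\qquad\tau(M)=\frac1L\sum_iM\cdot C_i .$$
Suppose that $d$ and the $u_a$ are $O(1)$. Then Lemma 4 gives $M\cdot C=\tau(M)+\alpha\sum_au_a+o(n)$. Since $M\equiv dC+(M\cdot C-dk)F-\sum_au_aE_a$, we obtain
$$\begin{aligned}
M^2&=2d\,\tau(M)-\sum_a\rho_a^2+o(n),\\
K\cdot M&=-2\tau(M)+\sum_a(\beta^2u_a+\alpha^2u_a')+o(n),\\
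\Sigma\cdot M&=\tau(M)+\alpha\sum_a\rho_a+o(n).
\end{aligned}\tag{3}$$
We shall also use the identities
$$\beta^2u_a+\alpha^2u_a'=\beta\rho_a+\alpha u_a'=(\beta-\alpha)\rho_a+d\alpha\beta.\tag{4}$$

### The vector field

View $A\partial_x+B\partial_z$ as a rational vector field on $X$, and let $-G$ be its divisor of zeros and poles. Removing that divisor gives a section $v$ of $T_X\otimes\mathcal O(G)$ whose zero scheme $Z$ is finite. Writing $|\cdot|$ for length, we have
$$|Z|=c_2\big(T_X\otimes\mathcal O(G)\big)=n+4-K\cdot G+G^2.\tag{5}$$

Call a smooth rational curve $\Gamma\subset X$ *invariant* if $v$ is tangent to it. In that case $v$ restricts to a nonzero section of $T_\Gamma\otimes\mathcal O(G)$. Otherwise it gives a nonzero section of the normal bundle twisted by $G$. So, in every characteristic,
$$G\cdot\Gamma+2=|Z\cap\Gamma|\ \text{ if }\Gamma\text{ is invariant},\qquad G\cdot\Gamma\ge-\Gamma^2\ \text{ otherwise}.\tag{6}$$
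Each $C_i$ is invariant, by Lemma 5.

Put
$$e=G\cdot F,\qquad m_a=G\cdot E_a,\qquad m_a'=e-m_a,\qquad r_a=m_a-e\alpha=e\beta-m_a'.$$
The integer $e$ is the pole order of the vector field along $\Sigma$, namely $\max(\deg_zA,\deg_zB-2)$. It is bounded, so we may assume it is constant. By (6), $m_a,m_a'\ge-2$. These numbers are therefore bounded too, and (3) applies to $G$.

Call $a\in D$ *good* if neither $E_a$ nor $E_a'$ is invariant.

**Lemma 6.** *We have $\tau(G)=o(n)$. All but $o(n)$ points $a$ are good, and $m_a,m_a'\ge1$ for good $a$.*

*Proof.* The cokernel of $\mathcal O_{\bigcup C_i}\to\bigoplus_i\mathcal O_{C_i}$ has length $\sum_{i<j}C_i\cdot C_j$. Tensoring with $\mathcal O_Z$ gives
$$\sum_i|Z\cap C_i|\le|Z|+\sum_{i<j}C_i\cdot C_j .$$
By (6), the left side equals $L(\tau(G)+2)$, which is therefore nonnegative. By (2), (3) and (5), the right side is $(2e+2)\tau(G)+O(n)$. Since $L\to\infty$, we get $\tau(G)=o(n)$.

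If $E_a$ is invariant, each $C_i$ with $a\in S_i$ crosses it transversally, and $v$ must vanish at the crossing. The same holds for $E_a'$ and the $C_i$ with $a\notin S_i$. Thus
$$\sum_{a\text{ not good}}\min(\pi_a,1-\pi_a)\le\frac1L\sum_i|Z\cap C_i|=o(n).$$
By Lemma 4, only $o(n)$ points are not good. The last claim follows from (6). ∎

### The tangency divisor

Since $A\ne0$, the section $d\varphi(v)$ of $\mathcal O(G+2F)$ is nonzero. Let $T$ be its divisor. In the affine plane, away from the blown-up points, $T$ is given by $A=0$. We have $T\cdot F=e$, $T\cdot E_a=m_a$ and $T\cdot E_a'=m_a'$. We record three facts.

- **(T1)** No invariant section of $\varphi$ is a component of $T$, because $v$ is generically nonzero along it and $\varphi$ restricts to an isomorphism on it. In particular, every divisor $M$ with $0\le M\le T$ has $0\le\tau(M)\le\tau(T)=o(n)$.
- **(T2)** If $a$ is good, neither $E_a$ nor $E_a'$ is a component of $T$.
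- **(T3)** Every node $N_a$ lies on $T$, because $d\varphi$ vanishes there.

The divisor $T$ has at most $e$ *horizontal* components, meaning components that dominate $\mathbb P^1$. Call such a component *separable* if its map to $\mathbb P^1$ is separable. An inseparable component exists only in characteristic $p>0$, and its degree over $\mathbb P^1$ is divisible by $p$.

Pass to a subsequence on which the number, degrees, multiplicities and separability of the horizontal components are constant. Assume also that, for uniformly random $a\in D$, the joint distribution of $m_a$ and of the numbers $u_a$ for these components converges. Denote the limiting random variables by $m,m',r,u,u',\rho$, and put $\bar r=\mathbb Er$.

By Lemma 6, $m$ and $m'$ are positive integers. By (3) and (5),
$$0\le\lim\frac{|Z|}n=1-\mathbb Er^2-\mathbb E(\beta^2m+\alpha^2m').\tag{7}$$

**Lemma 7.** *If $\Gamma$ is a sum of distinct separable horizontal components of $T$, then its variables satisfy*
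$$\mathbb E(\beta^2u+\alpha^2u')-\mathbb E\rho^2\ \ge\ \limsup\frac{\#\{a:N_a\in\Gamma\}}n .$$

*Proof.* Let $\gamma$ be a local equation of $\Gamma$. Then $d\varphi\wedge d\gamma$ defines a section of $\mathcal O(K+\Gamma+2F)|_\Gamma$. It is nonzero on every component, because $\Gamma$ is reduced and its components are separable. It vanishes at every $N_a\in\Gamma$. The number of such nodes is thus at most $(K+\Gamma+2F)\cdot\Gamma$. Now apply (3) and (T1). ∎

## 5. Proof of Theorem 1

### Step 1. Some horizontal component of $T$ is inseparable

Suppose not, and let $\Gamma$ be the sum of all the horizontal components, each taken once. For good $a$, (T2) and (T3) give $N_a\in\Gamma$, $u_a\le m_a$ and $u_a'\le m_a'$. By Lemma 7 and (7),
$$1\le\mathbb E(\beta^2u+\alpha^2u')\le\mathbb E(\beta^2m+\alpha^2m')\le1-\mathbb Er^2 .$$
So $r=0$ almost surely, and (4) gives $e\alpha\beta=1$. The positive integers $m=e\alpha$ and $m'=e\beta$ then satisfy $mm'=e=m+m'$. Hence $m=m'=2$ and $R=1/4$, which was excluded.

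Consequently the characteristic is a prime $p\le e$.

### Step 2. The section at infinity

Suppose first that $\Sigma$ is invariant. Then $0\le G\cdot\Sigma+2\le|Z|$ by (6). Using (3), (4) and (7), we get
$$\bar r\ge0,\qquad\mathbb Er^2+\beta\bar r+e\alpha\beta\le1.\tag{8}$$

Suppose instead that $\Sigma$ is not invariant. Then $G\cdot\Sigma\ge k$, so $\bar r\ge\alpha$. By (4) and (7),
$$1\ge\bar r(\bar r+\beta-\alpha)+e\alpha\beta\ge(e+1)\alpha\beta .$$
Also $e\beta=\bar r+\mathbb Em'\ge\alpha+1$, so $(e+1)\beta\ge2$. This case therefore forces $\alpha\le1/2$.

In both cases $p\le e\le1/(\alpha\beta)$. If $R<1/4$, this says that $p$ is exceptional, a contradiction.

From now on assume $R>1/4$. Then $\Sigma$ is invariant and (8) holds.

### Step 3. Integrality restricts the rate

Put
$$\mu=\mathbb Em'-1,\qquad\sigma=e\beta-1=\mu+\bar r .$$
Then $0\le\mu\le\sigma$. Since $e\beta\ge1$ and $\beta<1/2$, we have $e\ge3$. Since $e\alpha\beta\le1$ and $\alpha>1/2$, we have $\sigma<1$.

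Because $m'-1$ is an integer, $(m'-1)^2\ge m'-1$. As $r=\sigma-(m'-1)$, this gives $\mathbb Er^2\ge\sigma^2-2\sigma\mu+\mu$. Substituting in (8) yields
$$\sigma+\sigma^2+\mu(\alpha-2\sigma)\le\beta=\frac{1+\sigma}e.\tag{9}$$

The left side is affine in $\mu$. So (9) also holds with $\mu$ replaced by at least one of the endpoints $0$ and $\sigma$. The endpoint $0$ gives $\sigma\le1/e$. The endpoint $\sigma$ gives
$$\psi(\sigma):=e\sigma(2-\sigma)-(1+\sigma)^2\le0 .$$
For $e\ge4$, the concave function $\psi$ has $\psi(1/e)=1-3/e-1/e^2>0$ and $\psi(1)=e-4\ge0$. It is therefore positive on $[1/e,1)$. We conclude that
$$\sigma\le1/e\qquad\text{if }e\ge4.\tag{10}$$

For every $e\ge3$ we also have
$$\sigma<\beta,\quad\text{equivalently}\quad(e-1)\beta<1.\tag{11}$$
This follows from (10) when $e\ge4$, and from $\beta<1/2$ when $e=3$.

### Step 4. The characteristic divides $e$

Suppose that $T$ has a separable horizontal component $\Gamma$, of degree $d$ over $\mathbb P^1$. By Step 1, $d\le e-1$. By (11), the number $y=d\beta$ lies in $[\beta,1]$.

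By (T1), $\Sigma$ is not a component of $T$, so $0\le\Gamma\cdot\Sigma\le T\cdot\Sigma$. Hence $\bar\rho=\mathbb E\rho$ satisfies $0\le\bar\rho\le\bar r$.

For good $a$ we have $u_a'\le m_a'$. If equality holds, then $T-\Gamma$ misses $E_a'$, and so $N_a\in\Gamma$ by (T3). The indicator of the event $N_a\in\Gamma$ is therefore at least $u_a'-(m_a'-1)$. Lemma 7 and (4) give
$$\beta\bar\rho+\alpha\,\mathbb Eu'-\mathbb E\rho^2\ge\mathbb Eu'-\mu .$$
Here $\mathbb Eu'=y-\bar\rho$. Since $u'^2\ge u'$, we also have $\mathbb E\rho^2\ge y^2+(1-2y)(y-\bar\rho)$. It follows that
$$\mu\ \ge\ \beta+(y-\beta)(1-y)-(1+2\beta-2y)\bar\rho\ \ge\ \beta-\bar\rho\ \ge\ \beta-\bar r .$$
Thus $\sigma\ge\beta$, contradicting (11).

All horizontal components are therefore inseparable, and $p$ divides $T\cdot F=e$. If $e\ge4$, then (10) gives $1/e\le\beta\le1/e+1/e^2$. So $p$ is exceptional, a contradiction.

### Step 5. The case $e=p=3$

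It suffices to prove $\mu=0$. Then (9) gives $\sigma\le1/3$, so $3$ is exceptional, a contradiction. Suppose therefore that $\mu>0$. Note that $\mu\le\sigma<\beta$.

The horizontal part of $T$ is a single inseparable curve $\Gamma$ of degree $3$, so $A=a_0(x)+a_1(x)z^3$ with $a_1\ne0$. Since $\Sigma$ is invariant, $B=\sum_{j=0}^4b_j(x)z^j$. The variable $m$ equals $1$ with probability $\mu$ and $2$ with probability $1-\mu$. Hence
$$g:=G\cdot C=\alpha(2-\mu)n+o(n).$$

Give $x$ weight $1$ and $z$ weight $k$. On the graph of a general polynomial $P$ of degree $k$, the section $d\varphi(v)$ is $A(x,P)$, and the normal component of $v$ is $B(x,P)-A(x,P)P'$. These are sections of line bundles of degrees $g+2$ and $g+k$. So $A$ and $B$ have weighted degrees at most $g+2$ and $g+k+1$.

Let $a$ be good, and put $\xi=x-a$ and $\zeta=z-w(a)$. Let $\nu$ be the smaller of the orders of $A$ and $B$ at $(a,w(a))$. In the chart $\zeta=\xi\lambda$, the vector field is
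$$A\,\partial_\xi+\xi^{-1}(B-\lambda A)\,\partial_\lambda .$$
Since $E_a$ is not invariant, the degree-$\nu$ parts of $A$ and $B$ must be $\xi H$ and $\zeta H$ for some nonzero form $H(\xi,\zeta)$. The field then vanishes to order exactly $\nu$ along $E_a$, so $m_a=\nu$. Put $\Theta=A_x+B_z$.

- If $m_a=1$, then $H$ is a nonzero constant. So $\Theta$ takes the value $2H\ne0$ at $(a,w(a))$.
- If $m_a=2$, then $A_z=0$ forces $H=c\xi$ for a constant $c$. So $B_{zz}=2b_2$ vanishes at $a$. The linear part of $\Theta$ is $3c\xi=0$, so $\Theta$ vanishes to order at least $2$ at $(a,w(a))$.

Thus $b_2$ has at least $(1-\mu)n-o(n)$ roots, while its degree is at most $g-k+1$. Since
$$1-\mu-\alpha(2-\mu)+\alpha^2=\beta(\beta-\mu)>0,$$
we get $b_2=0$. Hence $\Theta=\theta_0(x)+\theta_1(x)z^3$, and
$$W=\theta_1A-a_1\Theta=a_0\theta_1-a_1\theta_0$$
is a polynomial in $x$ of degree at most $2g-3k+3$.

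We claim $W\ne0$. Otherwise $\Theta$ would vanish on the image of $\Gamma$ in the plane. By (T2) and (T3), that image contains $(a,w(a))$ for every good $a$. Since $\mu>0$, some good $a$ has $m_a=1$, and $\Theta$ does not vanish there.

Finally, $W$ has a double root at every good $a$ with $m_a=2$, because both $A$ and $\Theta$ vanish there to order at least $2$. So
$$2(1-\mu)\le2\alpha(2-\mu)-3\alpha^2 .$$
This rearranges to $2\beta\mu\ge2\beta^2+\alpha^2$, contradicting $\mu<\beta$. Theorem 1 is proved. ∎

## 6. What is not proved

The argument gives no numerical values for $\varepsilon$ and $L$, and no decoding algorithm. We do not claim that the Johnson radius is tight for every exceptional prime. In particular, rate $1/2$ in characteristic two remains open. So does constant list size beyond the Johnson radius at rate $1/4$ in odd characteristic, which is the equality case of Step 1.
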